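\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Fuchsian groups and finite classical groups]{Asymptotics of the number of epimorphisms from Fuchsian groups to finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Settling a conjecture of Liebeck and Shalev, we show that for every Fuchsian group $\Gamma$, almost all homomorphisms from $\Gamma$ to a finite simple classical group of large rank are surjective. There is no restriction on $\Gamma$, on the size of the field, or on the characteristic. We also express the asymptotic number of homomorphisms in terms of the numbers of elements of given order. The proofs rest on two character estimates which hold in every characteristic, including $2$: a bound of Fomin--Lulov type for sums over torsion elements, and a bound for fourth moments.
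\end{abstract}

\maketitle

\section{Introduction}

How many solutions does the system $x^2=y^3=z^7=xyz=1$ have in a large finite classical group, and how many of these solutions generate the group? Without the last equation, the first question is about counting elements of given order. For involutions, with the field fixed and the dimension growing, it was answered by Fulman, Guralnick and Stanton \cite{FGS}. The second question is a case of a conjecture of Liebeck and Shalev \cite[p.~323]{LS3}. They conjectured that for any Fuchsian group $\Gamma$, and simple classical groups $S$ of rank large in terms of $\Gamma$, a random homomorphism $\Gamma \to S$ is onto with probability tending to $1$ as $|S| \to \infty$.

As in \cite{LS3}, a Fuchsian group is a group of one of two kinds. The first kind has generators $x_1,\dots,x_d$ and $h$ further generators, with relations
\[ x_1^{m_1}=\cdots=x_d^{m_d}=x_1\cdots x_d\, w=1, \]
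where $w$ is the product of $h/2$ commutators, or of $h$ squares, of the further generators. The second kind is the free product of cyclic groups $\langle x_i\rangle$ of orders $m_1,\dots,m_d$ and a free group of rank $h-1$. In both cases $m_i \geq 2$, and one requires that
\[ \mu=\mu(\Gamma)=h-2+\sum_{i=1}^d \left(1-\frac{1}{m_i}\right)>0. \]
Let $j_m(S)$ be the number of $x \in S$ with $x^m=1$, and let $p(S)$ be the smallest index of a proper subgroup of $S$. We prove the conjecture in the following quantitative form.

\begin{theorem} \label{main}
Let $\Gamma$ be a Fuchsian group and let $\eps>0$. There is an $n_0$ such that the following hold for every prime power $q$ and every finite simple classical group $S$ over $\FF_q$ whose natural module has dimension $n \geq n_0$.
\begin{enumerate}
\item There is an $\eta$ with $|\eta| \leq q^{-\mu n/4}$ such that
\[ |\Hom(\Gamma,S)|=(1+\eta)\,|S|^{h-1} \prod_{i=1}^d j_{m_i}(S). \]
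\item The proportion of homomorphisms $\Gamma \to S$ which are not surjective is at most $p(S)^{-\mu+\eps}$.
\end{enumerate}
\end{theorem}

For example, every finite simple classical group of large rank is a Hurwitz group, and almost every solution of the system above generates it. As another example, fix an even $q$ and $d \geq 5$. Combining part 1 with the involution count of \cite{FGS}, the number of solutions of $x_1^2=\cdots=x_d^2=x_1\cdots x_d=1$ in $Sp(2r,q)$ is asymptotic, as $r \to \infty$, to
\[ \frac{q^{d(r^2+r)}}{|Sp(2r,q)|} \prod_{i \geq 1} (1+1/q^{2i})^d . \]

For alternating groups, the existence of epimorphisms is due to Everitt \cite{E} and the probabilistic statement to Liebeck and Shalev \cite{LS2}; see also \cite{MS}. For classical groups, the conjecture was proved in \cite{LS3} when $\Gamma$ has genus at least $2$ (at least $3$ if $\Gamma$ is not oriented). Liebeck, Shalev and Tiep \cite{LST} used the character bounds of \cite{BLST} to treat some groups of smaller genus, for large $q$ satisfying congruence conditions. The closest earlier work on part 1 is that of Larsen, Taylor and Tiep \cite{LTT}. They prove its analogue for $GL(n,q)$ when $\Gamma$ is cocompact, oriented and not among $32$ exceptions, and $q$ is large and prime to the $m_i$. Many classical groups of large rank were shown to be Hurwitz by explicit constructions in \cite{LT}, \cite{LTW}.

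Two character estimates drive the proof. The first is an averaged analogue of the bound of Fomin and Lulov \cite{FL} for symmetric groups.

\begin{theorem} \label{FL}
Fix $m$ and $\eps>0$. If $n$ is large enough, then every $\chi \in \Irr(S)$ satisfies
\[ \Big| \sum_{x \in S,\ x^m=1} \chi(x) \Big| \leq j_m(S)\, \chi(1)^{1/m+\eps}. \]
\end{theorem}

The second (Corollary \ref{sub}) says that if $\chi(1)^2=|S|^{1-y}$, then
\[ \frac{1}{|S|} \sum_{g \in S} |\chi(g)|^4 \leq |S|^{2(1-\sqrt{y})^2+o(1)}. \]
It is needed for subgroups such as $GL(n/2,q^2).2$, where the torsion generators can map to outer automorphisms. Characters enter through the following formula of Frobenius (see \cite[Section 3]{LS2}).

\begin{lemma} \label{frob}
Let $H$ be a finite group, and let $\lambda_i$ be a class function on $H$ supported on the solutions of $x^{m_i}=1$. Then
\[ \sum_{\rho \in \Hom(\Gamma,H)} \prod_{i=1}^d \lambda_i(\rho(x_i)) = |H|^{h-1} \sum_{\psi \in \Irr(H)} \frac{\nu(\psi)}{\psi(1)^{h+d-2}} \prod_{i=1}^d \sum_{x \in H} \lambda_i(x)\psi(x), \]
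where $\nu(1)=1$ and $|\nu(\psi)| \leq 1$.
\end{lemma}

Here $\nu=1$ if $w$ is a product of commutators, and $\nu$ is the $h$th power of the Frobenius--Schur indicator if $w$ is a product of squares. For a free product, $\nu(\psi)=0$ for $\psi \neq 1$.

The sections are arranged as follows. Section \ref{Sums} proves both estimates up to a factor $q^{o(n^2)}$. Section \ref{Count} deduces Theorem \ref{FL} and counts homomorphisms. Section \ref{Red} treats reducible subgroups, and Section \ref{Irred} treats irreducible ones. Two ideas are adapted from earlier work. Bounding character values by passing to a Levi subgroup comes from \cite{BLST}, and the tensor power argument of Section \ref{Count} comes from \cite{GLT1}, \cite{GLT2}.

We end the introduction with three comments. First, part 2 of Theorem \ref{main} uses the classification of finite simple groups, through results on maximal subgroups; part 1 does not. Second, we have not made $n_0$ explicit, and it would be worthwhile to do so for the Hurwitz group. Third, we expect Theorem \ref{FL} to hold for characters of almost simple groups and sums over outer cosets. This would shorten Section \ref{Irred} considerably.

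\section{Character sums} \label{Sums}

The aim of this section is Theorem \ref{crude}, on which all later counts depend. We first fix notation for the whole paper.

Let $V$ be an $n$-dimensional space over $\FF=\FF_Q$, with no form (the linear case) or with a nondegenerate unitary, symplectic or quadratic form. Here $Q=q^2$ in the unitary case and $Q=q$ otherwise. If $q$ is even, quadratic spaces have even dimension. Let $\Omega(V)$ be the associated quasisimple group, let $S=P\Omega(V)$, and let $P\Delta(V)$ be the group of similarities modulo scalars. Let $G=\bG^F$ be the corresponding adjoint group, with Weyl group $W$, root system $\Phi$ and $N$ positive roots. Thus $G=P\Delta(V)$, except that $G$ has index $2$ for even dimensional quadratic spaces.

We write $a \lesssim b$ if $a \leq q^{o(n^2)}b$, and $a \approx b$ if also $b \lesssim a$. The $o(n^2)$ term, and all implied constants, may depend on $m$ or $\Gamma$ and on constants fixed in advance, but not on $q$ or on any other data. The following quantities are $\lesssim 1$:
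\begin{itemize}
\item $|W|$ and $[P\Delta(V):S]$;
\item the number of components of the centralizer of an element of $\bG$;
\item the class numbers of $G$ and its Levi subgroups (see \cite{FG}), and hence of their subgroups and extensions of index $\lesssim 1$.
\end{itemize}
A connected linear algebraic group over $\FF_q$ of rank $O(n)$ and dimension $D$ has $\approx q^D$ rational points.

For a class function $\psi$ on a finite group $H$, put
\[ f_m(\psi)=\sum_{x \in H,\ x^m=1} \psi(x), \qquad \|\psi\|_r^r=\frac{1}{|H|}\sum_{g \in H} |\psi(g)|^r . \]
If $H \leq K$, then Frobenius reciprocity gives
\begin{equation} \label{ind}
f_m(\psi)/|H|=f_m(\Ind_H^K \psi)/|K| .
\end{equation}

We begin with Green functions. Let $\bC \leq \bG$ be an $F$-stable connected reductive subgroup of maximal rank $\ell$, with Weyl group $W_C$. For a unipotent $u \in \bC$, let $\mathcal{B}_u$ be its Springer fibre, of dimension $d_u$. Let $Z_u$ be its centralizer, of dimension $2d_u+\ell$, and let $A_u=Z_u/Z_u^{\circ}$. Normalize the Springer action so that $H^0(\mathcal{B}_u)$ is trivial. For a $W_C$-module $Y$, put
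\[ H_Y(u)=\Hom_{W_C}(Y,H^*(\mathcal{B}_u)). \]
Let $b(Y)$ be the least $j$ such that $Y$ has a constituent in common with $\Sym^j$, the $j$th symmetric power of the $\ell$-dimensional reflection module. For each $F$-stable $E \in \Irr(W_C)$, fix an extension $\tilde{E}$ to the coset $W_CF$, and put $Q_E(u)=\Tr(F,H_E(u))$ for $u \in \bC^F$.

Since all simple factors of $\bC$ are classical, the following hold in every characteristic.
\begin{itemize}
\item[(G1)] $H^*(\mathcal{B}_u)$ vanishes in odd degrees, and every $\rho \in \Irr(A_u)$ occurring in it occurs in degree $2d_u$ \cite[Theorems 24.4 and 24.8]{Lu3}.
\item[(G2)] For such a $\rho$ there is an $E^* \in \Irr(W_C)$ with $b(E^*) \geq d_u$, such that $H_{E^*}(u)$ is $\rho$ placed in degree $2d_u$. This is the Springer correspondence \cite{Lu2}.
\item[(G3)] The Deligne--Lusztig Green function of the torus of type $z \in W_CF$ is $Q_z=\sum_E \tilde{E}(z)Q_E$ \cite{Lu4}, \cite{Sh}.
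\end{itemize}

Lemma \ref{green} uses positivity to isolate one unipotent class in the orthogonality relations.

\begin{lemma} \label{green}
Let $E \in \Irr(W_C)$ be $F$-stable, and let $\mathcal{O}$ be the $\bC$-class of a unipotent element $u \in \bC^F$.
\begin{enumerate}
\item Suppose that $\mathcal{O}$ meets the unipotent radical of a parabolic subgroup of $\bC$, not necessarily $F$-stable, whose Levi factor has Weyl group $W_L$ and $N_L$ positive roots. Let $Y=\Ind_{W_L}^{W_C}\sgn$. Then
\[ \frac{1}{|\bC^F|} \Big| \sum_{v \in \mathcal{O}^F} Q_E(v) \Big| \lesssim q^{-N_L-b(E \otimes Y)} . \]
\item There is an $E^* \in \Irr(W_C)$ with $b(E^*) \geq d_u$ and $|Q_E(u)| \lesssim q^{d_u-b(E \otimes E^*)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r_0$ so that $F^{r_0}$ is split, fixes a representative of every unipotent class, and acts trivially on the component groups. In part 1, require also that it fixes the parabolic subgroup and a point of $\mathcal{O}$ in its radical. If $F^{r_0}$ acts on a space $X$, let $\langle X \rangle$ be the sum of $|\xi|^{1/r_0}$ over its eigenvalues $\xi$.

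Let $S_u$ be the graded dual of the polynomial ring $H^*(BZ_u^{\circ})$. For $a \in A_u$, Steinberg's order formula says that $1/|(Z_u^{\circ})^{aF}|=q^{-\dim Z_u}\Tr(aF,S_u)$, and this series converges absolutely. The rational classes in $\mathcal{O}^F$ are obtained by twisting $u$ by $A_u$. Averaging over $A_u$ therefore gives, for any equivariant local system $\mathcal{H}$ on $\mathcal{O}$ with a Frobenius structure,
\begin{equation} \label{mass}
\frac{1}{|\bC^F|} \sum_{v \in \mathcal{O}^F} \Tr(F,\mathcal{H}_v)=q^{-\dim Z_u} \Tr\big(F,(\mathcal{H}_u \otimes S_u)^{A_u}\big).
\end{equation}

Let $Y$ be any $W_C$-module with $\dim Y \lesssim 1$, and let $r$ be a multiple of $r_0$. Apply \eqref{mass} to $F^r$ and $H_E \otimes H_Y$, and sum over representatives $v$ of the unipotent classes. By (G3) and the orthogonality relations for Green functions \cite{DL},
\begin{multline*}
\sum_v q^{-r\dim Z_v} \Tr\big(F^r,(H_E(v) \otimes H_Y(v) \otimes S_v)^{A_v}\big) \\
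=\sum_{j \geq 0} \dim \Hom_{W_C}(E \otimes Y,\Sym^j)\, q^{-r(\ell+j)}.
\end{multline*}
By (G1) no signs occur. So each side is an absolutely convergent sum of $(r/r_0)$th powers of a fixed multiset of nonzero numbers. These power sums determine the multiset, so the two multisets are equal. Keeping only the class of $u$, we get
\begin{equation} \label{pos}
q^{-\dim Z_u} \big\langle (H_E(u) \otimes H_Y(u) \otimes S_u)^{A_u} \big\rangle \lesssim q^{-b(E \otimes Y)}.
\end{equation}
Here the right side was estimated by writing the symmetric algebra as the tensor product of the invariants and the coinvariants.

For part 1, work over $\FF_{q^r}$. The Green function of the Levi factor attached to $\sgn$ is $q^{rN_L}$ times the characteristic function of the identity. By transitivity of induction, $q^{-rN_L}Q_Y(v)$ is the number of rational conjugates of the parabolic subgroup whose radical contains $v$. This is nonnegative, and positive for some rational $v \in \mathcal{O}$. Hence
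\[ \Tr(F^r,H_Y(u)^{A_u}) \geq q^{rN_L}/|A_u| \]
for all multiples $r$ of $r_0$. So $F^{r_0}$ has an eigenvalue of modulus at least $q^{r_0N_L}$ on $H_Y(u)^{A_u}$. The space in \eqref{pos} contains $(H_E(u) \otimes S_u)^{A_u} \otimes H_Y(u)^{A_u}$. Part 1 now follows from \eqref{mass} and \eqref{pos}.

For part 2, let $X$ be the $A_u$-isotypic component of $H_E(u)$ with $\langle X \rangle$ largest, say of type $\rho$. Then $|Q_E(u)| \lesssim \langle X \rangle$. The top cohomology of $\mathcal{B}_u$ is a permutation module, so by (G1) it contains the dual of $\rho$. Let $E^*$ correspond to this dual in (G2). Take $Y=E^*$ in \eqref{pos} and keep only the degree $0$ part of $S_u$. This gives $q^{-2d_u}\, q^{d_u} \langle X \rangle \lesssim q^{-b(E \otimes E^*)}$.
\end{proof}

Next we need some combinatorics of Weyl groups. Put $e=2$ in the linear and unitary cases, where the weights of $V$ are $e_1,\dots,e_n$. Put $e=4$ in the other cases, where the nonzero weights are $\pm e_i$. A \emph{block system} $J$ is a partition of the nonzero weights into blocks, of sizes $c_1,c_2,\dots$. When $e=4$ we require that negation permutes the blocks, and write $j \mapsto j^*$ for this permutation. Let $\Phi_J$ consist of the roots, other than $\pm 2e_i$, which are differences of two weights in one block. Let $W_J$ be its Weyl group, and put $N_J=|\Phi_J|/2$. Then
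\[ eN=n^2+O(n), \qquad eN_J=\sum_j c_j^2+O(n). \]

For a semisimple element $s^*$ of the dual torus, let $\Phi_*=\{\alpha \in \Phi : \alpha^{\vee}(s^*)=1\}$. Its Weyl group $W_*$ is a product of groups $S_a$, $B_a$, $D_a$ acting on disjoint sets of coordinates. For an irreducible character $E$ of any reflection subgroup, put $\beta(E)=b(E \otimes \sgn)$. Note that $\beta$ does not increase when we pass to a constituent of the restriction to a reflection subgroup.

\begin{lemma} \label{comb}
Let $E \in \Irr(W_*)$, and let $\kappa$ be a constituent of its restriction to $W(\Phi_* \cap \Phi_J)$. Then there are real numbers $0 \leq r_j \leq c_j$ with
\[ \sum_j r_j^2 \leq e\beta(\kappa)+O(n), \qquad \Big(\sum_j r_j\Big)^2 \geq e\beta(E)-O(n). \]
\end{lemma}

\begin{proof}
We view partitions as vectors, with Euclidean norm $\|\cdot\|$. The usual formulas for $b$ give $\beta(\lambda)=\|\lambda\|^2/2+O(a)$ for $S_a$, and $\beta(\lambda,\lambda')=\|\lambda\|^2+\|\lambda'\|^2+O(a)$ for a bipartition $(\lambda,\lambda')$ labelling a character of $B_a$ or $D_a$. If $\lambda$ occurs in the Littlewood--Richardson product of partitions $\lambda_j$, then it is dominated by their sum and dominates their union. Hence
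\begin{equation} \label{LR}
\sum_j \|\lambda_j\|^2 \leq \|\lambda\|^2 \leq \Big\| \sum_j \lambda_j \Big\|^2 .
\end{equation}
For each factor of $W_*$ we define a vector $v$, and a vector $v_j$ for each block.

First take a factor $S_a$, permuting a set of $a$ weights, on which $E$ has label $\lambda$. This set is partitioned by the blocks, and $\kappa$ has a label $\lambda_j$ on the $j$th part. If $e=2$, put $v=\lambda$ and $v_j=\lambda_j$. If $e=4$, put $v=(\lambda,\lambda)$ and $v_j=(\lambda_j,\lambda_{j^*})$.

Now take a factor $B_a$ or $D_a$, with label $(\lambda,\lambda')$, and put $v=(2\lambda,2\lambda')$. Each pair $\{j,j^*\}$ determines a set of its coordinates. Restrict $(\lambda,\lambda')$ to the product of the groups of type $B$ on these sets, and choose a constituent lying over $\kappa$, with labels $(\lambda_j,\lambda_j')$. If $j=j^*$, put $v_j=(2\lambda_j,2\lambda_j')$. If $j \neq j^*$, put $v_j=v_{j^*}=(\lambda_j,\lambda_j')$. In the latter case the label of $\kappa$ on the corresponding symmetric group occurs in the product of $\lambda_j$ and $\lambda_j'$.

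Concatenate these vectors over all factors. Then $\|v\|^2=e\beta(E)+O(n)$, and the entries of $v_j$ have sum at most $c_j$. By \eqref{LR}, $\|v\| \leq \|\sum_j v_j\|$ and $\sum_j \|v_j\|^2 \leq e\beta(\kappa)+O(n)$. So we may take $r_j=\|v_j\|$.
\end{proof}

Fix an $F$-stable maximal torus $\bT$, and regard the elements of $WF$ as Frobenius maps on $\bT$. Suppose that $s^*$ is fixed by an element of $WF$. Since $\bG$ is adjoint, the elements fixing $s^*$ form one coset of $W_*$. For $z$ in this coset, $s^*$ defines a character $\theta_z$ of $\bT^z$. For each $E \in \Irr(W_*)$ stable under the coset, Lusztig's almost character is
\[ R_E=\frac{1}{|W_*|}\sum_z \tilde{E}(z) R_z(\theta_z), \]
where $R_z(\theta_z)$ is the Deligne--Lusztig character.

Let $g=su$ be the Jordan decomposition of an element of $G$, and let $\bC=C_{\bG}(s)^{\circ}$. After conjugating we view $s$ as an element of $\bT$, and write $\Phi_s$ and $W_s$ for the root system and Weyl group of $\bC$. If $\Phi_J \subseteq \Phi_s$, put $Y_J=\Ind_{W_J}^{W_s}\sgn$.

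\begin{lemma} \label{expand}
$R_E(su)$ is a linear combination, with coefficients $\lesssim 1$ not depending on $u$, of the numbers $Q_{E'}(u)$ for those $E' \in \Irr(W_s)$ with the following property. For every block system with $\Phi_J \subseteq \Phi_s$, there are $0 \leq r_j \leq c_j$ with
\[ \sum_j r_j^2 \leq e\, b(E' \otimes Y_J)+O(n), \qquad \Big(\sum_j r_j\Big)^2 \geq e\beta(E)-O(n). \]
\end{lemma}

\begin{proof}
Let $W_sz_s \subseteq WF$ be the coset giving the rational structure of $\bC$. The character formula \cite[Theorem 4.2]{DL} reads
\[ R_z(\theta_z)(su)=\frac{1}{|W_s|} \sum_{w \in W,\ wzw^{-1} \in W_sz_s} \theta_z(w^{-1}sw)\, Q_{wzw^{-1}}(u). \]
Substitute this into $R_E$ and consider one $w$ at a time. Conjugates of block systems are block systems with the same sizes, so we may suppose that $w=1$. The elements $z$ that occur then form a union of cosets $Kz_0$, where $K=W(\Phi_* \cap \Phi_s)$.

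We claim that $\theta_z(s)$ is constant on each such coset. Lift $s$ and $s^*$ to a rational cocharacter $\tilde{s}$ and a rational character $\tilde{s}^*$. Then $\theta_z(s)=\exp(2\pi i\langle \tilde{s}^*,(z-1)\tilde{s}\rangle)$. Multiplying $z$ by the reflection in $\alpha \in \Phi_* \cap \Phi_s$ changes the pairing by $\langle \tilde{s}^*,\alpha^{\vee}\rangle\langle \alpha,z\tilde{s}\rangle$, which is an integer. This proves the claim.

By (G3), the coefficient of $Q_{E'}(u)$ is thus a combination of traces on $(E \otimes E')^K$. It is $\lesssim 1$, and it vanishes unless $E$ and $E'$ have a common constituent on $K$. Suppose that they do. By Frobenius reciprocity, $b(E' \otimes Y_J)=\beta(E'')$ for some constituent $E''$ of $E'|_{W_J}$. Apply Mackey's formula to the restriction to $K$ of $\Ind_{W_J}^{W_s}E''$. After conjugating $J$ and $E''$ by an element of $W_s$, we find that $E$ and $E''$ have a common constituent $\kappa$ on $W(\Phi_* \cap \Phi_J)$. Since $\beta(\kappa) \leq \beta(E'')$, Lemma \ref{comb} applies.
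\end{proof}

We use the following consequences of Lusztig's classification \cite[Theorem 4.23 and 4.26]{Lu1}. To each $\chi \in \Irr(G)$ are attached an element $s^*$ and a family $\mathcal{F} \subseteq \Irr(W_*)$, with these properties.
\begin{itemize}
\item[(L1)] The projection of $\chi$ to the span of the Deligne--Lusztig characters is a combination of the orthonormal functions $R_E$ with $E \in \mathcal{F}$.
\item[(L2)] $\chi(1) \gtrsim q^{N-\beta(E)}$ for every $E \in \mathcal{F}$. Indeed $\chi(1) \approx q^{N-a(E \otimes \sgn)}$, and the $a$-invariant is at most the $b$-invariant.
\item[(L3)] If $E$ is the special character in $\mathcal{F}$, then $\pm R_E$ is a nonnegative combination of irreducible characters, in which $\chi$ has coefficient at least $2^{-n}$.
\end{itemize}
We also use Geck's theorem \cite[Section 2.7]{GM}: for any $F$-stable conjugacy class of $\bG$, the characteristic function of its set of rational points is a combination of Deligne--Lusztig characters.

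\begin{theorem} \label{crude}
Let $\chi \in \Irr(G)$, and write $\chi(1)^2=|G|^{1-y}$. Then
\begin{enumerate}
\item $|f_m(\chi)| \lesssim |G|^{1-1/m}\chi(1)^{1/m}$;
\item $\|\chi\|_4^4 \lesssim |G|^{2(1-\sqrt{y})^2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For part 1, Geck's theorem and (L1) reduce us to bounding $f_m(R_E)$ for $E \in \mathcal{F}$. By Lemma \ref{expand}, $f_m(R_E)/|G|$ is a combination, with $\lesssim 1$ terms and coefficients $\lesssim 1$, of sums
\[ |\bC^F|^{-1}\sum_{v \in \mathcal{O}^F}Q_{E'}(v). \]
Here $\mathcal{O}$ is the class of a unipotent $u \in \bC=C_{\bG}(s)^{\circ}$ with $(su)^m=1$.

Write $m=m'm''$, with $m'$ prime to $q$ and $m''$ a power of the characteristic. Lift $s$ and $u$ to act on $V$ over the algebraic closure, as isometries if $e=4$. Then $s$ has at most $m'$ eigenvalues, and $(u-1)^{m''}=0$. We construct a cocharacter of $\bC$ which contracts $u$ to $1$.

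If $e=2$, we grade each eigenspace of $s$ by splitting the flag of kernels of the powers of $u-1$. This needs at most $m''$ weights, which we take from the set $\{m''-1,m''-3,\dots,1-m''\}$. If $e=4$, we do the same on one of each pair of dual eigenspaces, and use the dual grading on the other. A self-dual eigenspace has a $u$-stable decomposition $(X \oplus X') \perp V_0$, where $X$ and $X'$ are totally singular and each Jordan block size occurs at most twice in $V_0$ \cite[Chapters 3 and 6]{LSe}. So $\dim V_0=O(1)$. We grade $X$ and $X'$ as before, using the same set of weights, and we use any contracting cocharacter on $V_0$.

Thus $u$ lies in the radical of a parabolic subgroup of $\bC$ whose Levi factor contains $\Phi_J$, for a block system with at most $m$ blocks apart from $O(1)$ singletons. By part 1 of Lemma \ref{green}, our sum is $\lesssim q^{-N_J-b(E' \otimes Y_J)}$. By Lemma \ref{expand} and the Cauchy--Schwarz inequality,
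\[ e\big(N_J+b(E' \otimes Y_J)\big) \geq \sum_j (c_j^2+r_j^2)-O(n) \geq \frac{e(N+\beta(E))}{m}-O(n). \]
Since $|G| \approx q^{2N}$, (L2) shows that $q^{-N-\beta(E)} \lesssim \chi(1)/|G|$. This proves part 1.

For part 2, note that $\|\varphi\|_4^4=\langle \varphi^2,\varphi^2\rangle$ is monotone on nonnegative combinations of characters. By (L3), it suffices to bound $\|R_E\|_4^4$ with $E \in \mathcal{F}$. Since $G$ has $\lesssim 1$ classes, it suffices to bound $|R_E(g)|^4/|C_G(g)|$ for each $g=su$. We have $|C_G(g)| \approx q^{2d_u}$. By Lemma \ref{expand} and part 2 of Lemma \ref{green},
\[ |R_E(g)|^4/|C_G(g)| \lesssim q^{2d_u-4b(E' \otimes E^*)} \]
for some $E'$ as in Lemma \ref{expand} and some $E^*$ with $b(E^*) \geq d_u$.

Cut each factor of $W_s$ into blocks according to the columns of the partition or bipartition labelling $E^*$. This gives a block system $J$ with $\Phi_J \subseteq \Phi_s$, such that $E^*$ occurs in $Y_J$ and $N_J \geq b(E^*)-O(n)$. Since $c^2-2r^2 \leq 2(c-r)^2$ for all real $c,r$,
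\begin{align*}
e\big(2d_u-4b(E' \otimes E^*)\big) & \leq 2\sum_j (c_j^2-2r_j^2)+O(n) \\
& \leq 4\Big(n-\sum_j r_j\Big)^2+O(n).
\end{align*}
By (L2), $\beta(E) \geq yN-o(n^2)$, so $n \geq \sum_j r_j \geq n\sqrt{y}-o(n)$. As $|G| \approx q^{2n^2/e}$, part 2 follows.
\end{proof}

The error terms allow us to change the group slightly.

\begin{cor} \label{sub}
Theorem \ref{crude} holds with $G$ replaced by any subgroup $H$ of index $\lesssim 1$ in $P\Delta(V)$. Part 2 also holds for any group containing such an $H$ as a normal subgroup of bounded index.
\end{cor}

\begin{proof}
Let $H \leq K$ have index $\iota \lesssim 1$, and let $\psi \in \Irr(H)$. Then $\Ind_H^K\psi$ has at most $\iota$ constituents $\chi$, counted with multiplicity, and $\psi(1) \leq \chi(1) \leq \iota\psi(1)$. So part 1 passes from $K$ to $H$ by \eqref{ind}. Part 2 does too, since $\|\psi\|_4^4 \leq \iota\|\chi\|_4^4$. Part 2 also passes from a normal subgroup of bounded index to the whole group, since restricting a character does not decrease $\|\cdot\|_4$.

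It remains to prove part 1 for $P\Delta(V)$ when $V$ is an even dimensional quadratic space. The sum over $G$ is bounded by restricting the character to $G$. The outer coset contains solutions of $x^m=1$ only if $m$ is even. Let $V_2$ be a hyperbolic plane. Consider the pairs $(x,x_2)$ of similarities of $V$ and $V_2$ which have the same multiplier $c$ and are both inner or both outer. Modulo scalars they form a subgroup $H$ of index $\lesssim 1$ in the adjoint group of $V \perp V_2$, so part 1 holds for $H$. The group $H$ maps onto $P\Delta(V)$ with kernel of order $\lesssim 1$.

If $x$ and $x_2$ are outer, then $x_2^2=c$ and $x$ has an eigenvalue $\pm\sqrt{c}$. So $x^m$ is scalar if and only if $(x,x_2)^m$ is scalar. Hence the sum of $\psi$ over the outer solutions in $P\Delta(V)$, multiplied by the order of the kernel, equals $(f_m(\psi)-f_m(\psi\delta))/2$ computed in $H$. Here $\delta$ is the sign character of $P\Delta(V)/G$. This gives the bound.
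\end{proof}

\section{Counting homomorphisms} \label{Count}

In this section we remove the factor $q^{o(n^2)}$ from part 1 of Theorem \ref{crude}, and prove part 1 of Theorem \ref{main}. From now on $n$ is large, and $C$ denotes an absolute constant. Every nontrivial character of $S$ has degree at least $q^{n/3}$ \cite{LaS}.

We quote the level theory of Guralnick, Larsen and Tiep. There are an absolute constant $c>0$ and a character $\Theta$ of $\Omega(V)$, with $|\Theta(g)| \leq 2|C_V(g)|$, such that every $\chi \in \Irr(\Omega(V))$ occurs in $\Theta^j$ for some $j$ with $\chi(1) \geq q^{cnj}$. See \cite[Section 1]{GLT1} for the linear and unitary groups, and \cite[Theorem 1.5 and Lemma 3.4]{GLT2} for the others.

\begin{lemma} \label{level}
If $\chi \in \Irr(S)$ has degree $q^{nL}$, then $\|\chi\|_{2k}^{2k} \leq q^{Ck^2L^2}$ for all $k \geq 1$. Moreover, for fixed $\eps>0$ and large $n$, $\sum_{\chi \in \Irr(S)} \chi(1)^{-\eps} \leq 2$.
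\end{lemma}

\begin{proof}
By Witt's lemma, $\Omega(V)$ has at most $q^{O(r^2)}$ orbits on $V^r$. So $\|\Theta^j\|_{2k}^{2k} \leq q^{O(j^2k^2)}$, which gives the first claim. The case $k=1$ shows that $S$ has at most $q^{CL^2}$ characters of degree at most $D=q^{nL}$. It also has $\lesssim 1$ characters in all. For large $n$ and $D \geq q^{n/3}$, the smaller of these two bounds is at most $D^{\eps/2}$. The second claim follows.
\end{proof}

\begin{lemma} \label{jm}
$j_m(S) \gtrsim |S|^{1-1/m}$.
\end{lemma}

\begin{proof}
Take a subspace $X$, totally singular if there is a form, of largest possible dimension divisible by $2m$. Let $x$ permute a basis of $X$ in cycles of length $m$. If there is a form, let $x$ act dually on a totally singular subspace paired with $X$. Let $x$ be trivial on a suitable complement. Then $x \in \Omega(V)$, and $V$ is the sum of a free $\FF\langle x\rangle$-module and a trivial module of bounded dimension.

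An element centralizing $x$ is determined by the images of module generators. In the linear case this leaves $Q^{n^2/m+O(n)}$ choices. Otherwise, the image of the $(i+1)$st free generator has prescribed inner products with a subspace of dimension $mi$, which leaves $Q^{n^2/(2m)+O(n)}$ choices. So the centralizer has order $\lesssim |S|^{1/m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FL}]
By Corollary \ref{sub} and Lemma \ref{jm},
\begin{equation} \label{weak}
|f_m(\psi)| \lesssim j_m(S)\psi(1)^{1/m} \qquad \text{for all } \psi \in \Irr(S).
\end{equation}
Fix a small $\gamma>0$, and write $\chi(1)=q^{nL}>1$. If $L \geq \gamma n$, then \eqref{weak} suffices.

Otherwise choose an integer $k$ with $\gamma n \leq kL \leq 2\gamma n$. The character $|\chi|^{2k}$ has at most $\|\chi\|_{4k}^{4k} \leq q^{4Ck^2L^2}$ constituents, counted with multiplicity. Each has degree at most $\chi(1)^{2k}$. By H\"older's inequality and \eqref{weak},
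\[ \left(\frac{|f_m(\chi)|}{j_m(S)}\right)^{2k} \leq \frac{f_m(|\chi|^{2k})}{j_m(S)} \leq q^{4Ck^2L^2+o(n^2)}\chi(1)^{2k/m}. \]
Taking roots gives the bound $\chi(1)^{1/m+4C\gamma+o(1)/\gamma}$. Now take $\gamma=\eps/(8C)$ and $n$ large.
\end{proof}

{\it Remark:} The exponent $1/m$ cannot be lowered. For example, let $m$ be a power of $2$, and let $\chi$ be the character of degree $2^n-2$ of $SL(n,2)$. Then $\chi(x) \geq 2^{n/m}-2$ whenever $x^m=1$.

\begin{proof}[Proof of part 1 of Theorem \ref{main}]
In Lemma \ref{frob}, the trivial character contributes $|S|^{h-1}\prod_i j_{m_i}(S)$. By Theorem \ref{FL}, the contribution of $\chi$ is at most $\chi(1)^{-\mu+d\eps}$ times this. Take $\eps$ small, and use Lemma \ref{level} and the bound $\chi(1) \geq q^{n/3}$ for $\chi \neq 1$.
\end{proof}

In particular, $|\Hom(\Gamma,S)| \gtrsim |S|^{1+\mu}$. We call a set of homomorphisms \emph{negligible} if its size is at most $q^{-cn^2}|S|^{1+\mu}$ for some fixed $c>0$. Lemma \ref{frob} and Corollary \ref{sub} also give the upper bound
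\begin{equation} \label{upper}
|\Hom(\Gamma,P\Delta(V))| \lesssim |P\Delta(V)|^{1+\mu}.
\end{equation}

\section{Reducible subgroups} \label{Red}

This section bounds the number of homomorphisms with reducible image. If $\rho(\Gamma)$ is reducible, let $X$ be a nonzero invariant subspace of least dimension. When $V$ has a form, $X$ is totally singular, nondegenerate, or a nonsingular line in an even characteristic quadratic space, and $\dim X \leq n/2$. There are $O(n)$ orbits of $S$ on such subspaces.

Given $\delta>0$, call $M<S$ \emph{$\delta$-large} if it is the stabilizer of such a subspace of dimension $k \leq \delta n$. In the linear case we also allow codimension $k \leq \delta n$. We also count the subgroups $O^{\pm}(n,q)<Sp(n,q)$, $q$ even, as $\delta$-large, with $k=1$. These subgroups account for the error term in part 2 of Theorem \ref{main}.

\begin{lemma} \label{large}
Given $\eps>0$ there is a $\delta>0$ such that, for large $n$, every $\delta$-large subgroup $M$ satisfies
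\[ |\Hom(\Gamma,M)| \leq [S:M]^{-1-\mu+\eps}\,|\Hom(\Gamma,S)| . \]
\end{lemma}

\begin{proof}
Let $\iota=[S:M]$, so that $q^{nk/2} \leq \iota \leq q^{2nk}$. Let $\pi=\Ind_M^S 1$. Then $\|\pi\|_2 \leq q^{Ck^2}$. For subspace stabilizers this follows by counting orbits on $2k$-tuples of vectors. For $O^{\pm}(n,q)$ it follows from $\pi(g) \leq |C_V(g)|$.

Fix a small $\eps_1>0$. We claim that if $\delta$ is small, then
\begin{equation} \label{res}
\langle \chi|_M,\chi|_M\rangle \leq (\iota\chi(1))^{\eps_1} \qquad \text{for all } \chi \in \Irr(S).
\end{equation}
Write $\chi(1)=q^{nL}$. By Lemma \ref{level}, the left side is
\[ \langle |\chi|^2,\pi\rangle \leq \|\chi\|_4^2\|\pi\|_2 \leq q^{2CL^2+Ck^2}. \]
This proves \eqref{res} when $L \leq \eps_1n/(2C)$. The left side is also at most $\iota \leq q^{2\delta n^2}$, which proves \eqref{res} for larger $L$.

Let $\psi \in \Irr(M)$ and $D=\iota\psi(1)$. The constituents of $\Ind_M^S\psi$ have degree at most $D$. By Lemma \ref{level} there are at most $2D^{\eps_1}$ distinct ones, and by \eqref{res} each has multiplicity at most $D^{2\eps_1}$. So \eqref{ind} and Theorem \ref{FL} give
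\[ |f_{m_i}(\psi)| \leq 2\iota^{-1}j_{m_i}(S)\,(\iota\psi(1))^{1/m_i+4\eps_1}. \]
Each $\psi$ occurs in some $\chi|_M$, and then $\psi(1) \geq \chi(1)/\iota$. So by \eqref{res},
\[ \sum_{\psi}\psi(1)^{-3\eps_1} \leq \sum_{\chi}(\iota\chi(1))^{\eps_1}(\iota/\chi(1))^{3\eps_1} \leq 2\iota^{4\eps_1}. \]
If $(4d+3)\eps_1 \leq \mu$, Lemma \ref{frob} now gives
\[ |\Hom(\Gamma,M)| \leq 2^{d+1}\,\iota^{-1-\mu+(4d+4)\eps_1}\,|S|^{h-1}\prod_i j_{m_i}(S). \]
The result follows from part 1 of Theorem \ref{main}.
\end{proof}

For the remaining parabolic subgroups we exploit the irreducibility of $X$.

\begin{lemma} \label{parab}
Let $P$ be the stabilizer in $G$ of a proper nonzero subspace $X$, totally singular if there is a form. The number of homomorphisms $\Gamma \to P$ which are irreducible on $X$ is $\lesssim |P|^{1+\mu}$.
\end{lemma}

\begin{proof}
Write $P=UL$, with $U$ the unipotent radical and $L$ a Levi factor. For $l \in L$, let $\lambda_i(l)$ be the number of $x \in Ul$ with $x^{m_i}=1$. Fix $\rho:\Gamma \to L$ irreducible on $X$. We claim that the number of lifts of $\rho$ to $P$ is
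\begin{equation} \label{lifts}
\lesssim |U|^{h-1}\prod_i \lambda_i(\rho(x_i)).
\end{equation}
For a free product this is clear. Otherwise there are $|U|^h\prod_i\lambda_i(\rho(x_i))$ ways to lift the generators so that $x_i^{m_i}=1$. We must show that a proportion $\lesssim 1/|U|$ of these satisfy $x_1\cdots x_dw=1$.

Let $U_2$ be the subgroup of $U$ acting trivially on $X^{\perp}$; in the linear case put $X^{\perp}=V$ and $U_2=1$. Then $U_2$ is central in $U$, and $U/U_2 \cong \Hom(X^{\perp}/X,X)$. Let $B$ be $U/U_2$ or $U_2$. Conjugate the lifts of the $x_i$, and multiply the other lifts on the left, by elements of $U$ or of $U_2$ respectively. This preserves the set of lifts. It changes the image of the relator in $B$ by the value of a homomorphism $B^{h+d} \to B$, with image $I_B$ say. Doing this first for $U/U_2$ and then for $U_2$, we see that the proportion in question is at most $\prod_B 1/|I_B|$. So it suffices to show that $|B/I_B| \lesssim 1$.

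Up to the action of the preceding part of the relator, the contributions to $I_B$ are as follows. A factor $x_i$ contributes $(1-x_i)B$, and a square $a^2$ contributes $(1+a)B$. A commutator $aba^{-1}b^{-1}$ contributes $(1-aba^{-1})B$ and $(a-aba^{-1}b^{-1})B$. Let $\xi$ be a character of $B$ trivial on $I_B$. Reading the relator from left to right, we find that $\xi$ is fixed by each $x_i$ and by each generator occurring in a commutator, and is inverted by each squared generator.

If $B=U/U_2$, then $\xi$ corresponds to a linear map $X \to X^{\perp}/X$ on which $\Gamma$ acts by prescribed scalars. As $X$ is irreducible, this map is determined by the image of one vector. If $B=U_2$, then $\xi$ corresponds to a sesquilinear or quadratic form on $X$ on which $\Gamma$ acts by prescribed scalars. A sesquilinear form of this kind is determined by the pairing with one vector, and at most $Q^n$ quadratic forms have a given polar form. So there are at most $Q^{2n}$ choices for $\xi$, which proves \eqref{lifts}.

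Now sum the right side of \eqref{lifts} over all $\rho \in \Hom(\Gamma,L)$, using Lemma \ref{frob}. For $\psi \in \Irr(L)$, the sum $\sum_l\lambda_i(l)\psi(l)$ equals $f_{m_i}(\psi)$ computed in $P$. By Harish-Chandra theory, $\Ind_P^G\psi$ has at most $|W|$ constituents counted with multiplicity. So \eqref{ind} and Theorem \ref{crude} give $|f_{m_i}(\psi)| \lesssim |P|^{1-1/m_i}\psi(1)^{1/m_i}$. The total is therefore
\[ \lesssim |P|^{1+\mu}\sum_{\psi \in \Irr(L)}\psi(1)^{-\mu} \lesssim |P|^{1+\mu}. \qedhere \]
\end{proof}

\begin{prop} \label{reducible}
Fix $\delta>0$. The homomorphisms $\Gamma \to S$ whose image is reducible but lies in no $\delta$-large subgroup form a negligible set.
\end{prop}

\begin{proof}
Here $\delta n<\dim X<(1-\delta)n$, so the stabilizer $M$ of $X$ in $G$ has index at least $q^{cn^2}$ for a fixed $c>0$. There are $\lesssim |M|^{1+\mu}$ homomorphisms to $M$ which are irreducible on $X$. If $M$ is parabolic this is Lemma \ref{parab}. If $X$ is nondegenerate it follows from \eqref{upper}, since $M$ maps to $P\Delta(X) \times P\Delta(X^{\perp})$ with kernel and index $\lesssim 1$. So each orbit of subspaces accounts for $\lesssim |G|^{1+\mu}[G:M]^{-\mu}$ homomorphisms.
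\end{proof}

\section{Irreducible subgroups} \label{Irred}

This section treats the irreducible maximal subgroups $M$ of $S$. There are $\lesssim 1$ conjugacy classes of them \cite{GLT0}. So it suffices to show, for each $M$ which is not $\delta$-large, that the homomorphisms into conjugates of $M$ form a negligible set, with a constant $c$ independent of $M$. Their number is at most
\[ [S:M]\,|\Hom(\Gamma,M)|. \]

If $|M| \leq |S|^{\mu/(2h+2d)}$, this is at most $|S|^{1+\mu/2}$. For larger $M$ we use Aschbacher's theorem, in the form given in \cite{KL}. We also use Liebeck's theorem \cite{Li} that the almost simple subgroups in Aschbacher's last class have order at most $\max(Q^{3n},(n+2)!)$. Comparing orders, we find a constant $t_0$, depending only on $\Gamma$, such that $M$ is one of the following.
\begin{itemize}
\item[(a)] The stabilizer of a decomposition of $V$ into $t \leq t_0$ similar summands, which are nondegenerate if $V$ has a form.
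\item[(b)] The stabilizer of a tensor decomposition with one factor of dimension at most $t_0$, of a structure over a subfield, or of a further form on $V$. We exclude $O^{\pm}(n,q)<Sp(n,q)$, which is $\delta$-large.
\item[(c)] The normalizer of an algebra $A$ of endomorphisms of $V$, of prime dimension $t \leq t_0$. Either $A$ is a field, or $A=\FF \times \FF$ decomposes $V$ into two totally singular subspaces.
\end{itemize}

\begin{prop} \label{ab}
The subgroups in {\rm (a)} and {\rm (b)} contribute a negligible set.
\end{prop}

\begin{proof}
There is a homomorphism $M \to T$ with kernel of order $\lesssim 1$, where $|M| \approx |T| \lesssim |S|^{1/2}$. In case (b), $T=P\Delta(V')$ for a classical space $V'$, and in case (a), $T=P\Delta(V') \wr S_t$. In case (b), \eqref{upper} gives $|\Hom(\Gamma,T)| \lesssim |T|^{1+\mu}$.

The same bound holds in case (a). Indeed, fix an action of $\Gamma$ on $t$ points, with orbits of sizes $t_j$ and point stabilizers $\Gamma_j$. The number of lifts to $T$ is
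\[ \prod_j |P\Delta(V')|^{t_j-1}\,|\Hom(\Gamma_j,P\Delta(V'))|. \]
Each $\Gamma_j$ is Fuchsian with $\mu(\Gamma_j)=t_j\mu$, so \eqref{upper} applies.

In both cases $[S:M]\,|\Hom(\Gamma,M)| \lesssim |S|\,|T|^{\mu} \lesssim |S|^{1+\mu/2}$.
\end{proof}

Case (c) is harder. Let $\hat{H}$ be the preimage of $M$ in $\Omega(V)$, taken modulo the elements lying in $A$. Let $H$ be the image in $\hat{H}$ of the centralizer of $A$. The map $M \to \hat{H}$ has kernel of order $\lesssim 1$, the index $[\hat{H}:H]$ divides $t$, and $|H| \approx |S|^{1/t}$. Moreover, $H$ has index $\lesssim 1$ in $P\Delta(V_A)$. Here $V_A$ is $V$ viewed as a space over the field $A$, or is one of the two totally singular subspaces. There are two types \cite[Sections 4.2 and 4.3]{KL}.
\begin{itemize}
\item \emph{Field type.} The group $P\Delta(V_A)$ is the group of $\FF_{q^t}$-points of an algebraic group $\bH$, and the outer elements of $\hat{H}$ are restrictions of Steinberg endomorphisms of $\bH$. If $t$ is odd, then $\hat{H} \leq (\bH^{\circ})^{\sigma^t} \rtimes \langle\sigma\rangle$ for a Steinberg endomorphism $\sigma$.
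\item \emph{Graph type.} Here $t=2$, $S$ is symplectic or orthogonal, and $P\Delta(V_A)$ is $PGL(n/2,q)$ or $PGU(n/2,q)$. The outer elements induce graph automorphisms.
\end{itemize}

We need two facts about the outer cosets. The first counts their torsion elements.

\begin{lemma} \label{outer}
The number of $x \in \hat{H} \setminus H$ with $x^m=1$ is $\lesssim |H|^{1-1/m}$.
\end{lemma}

\begin{proof}
We may assume that $t$ divides $m$. Suppose first that $t=2$. The number of square roots of $z$ in $\hat{H}$ is $\sum_{\psi}\epsilon(\psi)\psi(z)$, where $\epsilon$ is the Frobenius--Schur indicator. Sum this over the $z \in H$ with $z^{m/2}=1$. By Corollary \ref{sub}, the result is
\[ \lesssim \sum_{\psi \in \Irr(\hat{H})}|H|^{1-2/m}\psi(1)^{2/m} \lesssim |H|^{1-1/m}. \]

Now let $t$ be odd. Raising to a power prime to $m$, we may restrict attention to the coset of $\sigma$. Shintani descent \cite{DM} is a bijection from the classes in $(\bH^{\circ})^{\sigma^t}\sigma$ to the classes of $H_0=(\bH^{\circ})^{\sigma}$. It preserves centralizer orders, and takes $x$ to an element of the same order as $x^t$. So the proportion of the coset satisfying $x^m=1$ is $j_{m/t}(H_0)/|H_0|$. By Theorem \ref{crude}, this is $\lesssim |H_0|^{-t/m} \approx |H|^{-1/m}$.
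\end{proof}

The second fact is that part 1 of Theorem \ref{crude} extends to outer involutions.

\begin{lemma} \label{invol}
Let $t=2$, and let $Y$ be the set of involutions in $\hat{H} \setminus H$. Then $|\sum_{x \in Y}\psi(x)| \lesssim (|H|\psi(1))^{1/2}$ for all $\psi \in \Irr(\hat{H})$.
\end{lemma}

\begin{proof}
For $z \in H$, let $r(z)$ be the number of $x \in Y$ inverting $z$. By the Frobenius formula,
\begin{align*}
\frac{1}{|\hat{H}|}\sum_{\psi}\frac{|\sum_{x \in Y}\psi(x)|^4}{\psi(1)^2} & =\big|\{(y_1,\dots,y_4) \in Y^4: y_1y_2=y_3y_4\}\big| \\
& \leq \sum_{z \in H}r(z)^2 .
\end{align*}
Since $\sum_z|C_H(z)| \lesssim |H|$, it suffices to prove that $r(z) \lesssim |C_H(z)|^{1/2}$.

\vskip5pt
CASE 1: field type. Let $F_0$ be the Frobenius map of $\bH$ over $\FF_{q^2}$, and let $\bC=C_{\bH}(z)$. Each $x$ counted by $r(z)$ extends to a Steinberg endomorphism which preserves $\bC$ and has square $F_0$. These endomorphisms lie in one coset of $\bC$, hence in $\lesssim 1$ cosets of $\bC^{\circ}$. By the Lang--Steinberg theorem, two in the same coset of $\bC^{\circ}$ are conjugate by some $c \in \bC^{\circ}$. Both have square $F_0$, so $F_0(c)=c$. Hence a coset contains at most $|(\bC^{\circ})^{F_0}|/|(\bC^{\circ})^x| \approx |C_H(z)|^{1/2}$ of them.

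\vskip5pt
In the graph cases, lift $z$ to $GL(n/2,q)$ or $GU(n/2,q)$. Let $D$ be the dimension of its centralizer algebra, so that $|C_H(z)| \approx q^D$. For signs $\lambda$ and $\nu$, consider the bilinear forms $\mathsf{b}$ on $V_A$ with
\begin{equation} \label{forms}
\mathsf{b}(zv,w)=\lambda\mathsf{b}(v,zw), \qquad \mathsf{b}(w,v)=\nu\mathsf{b}(v,w).
\end{equation}
If one of them is nondegenerate, then the first condition defines a space of dimension $D$. Decompose $V_A$ into cyclic modules for $z$. The second condition determines the blocks below the diagonal from those above, and the diagonal blocks have total dimension at most $n$. So \eqref{forms} defines a space of dimension at most $D/2+n$.

\vskip5pt
CASE 2: $PGL(n/2,q)$. An outer involution is the inverse of the adjoint map of a nondegenerate symmetric or skew-symmetric form. It inverts $z$ exactly when the form satisfies \eqref{forms} for some $\lambda=\pm 1$. So $r(z) \lesssim q^{D/2}$.

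\vskip5pt
CASE 3: $PGU(n/2,q)$, with hermitian form $\mathsf{h}$. After scaling, an element counted by $r(z)$ is a semilinear map $x$ of $V_A$ such that, for some signs $\lambda$ and $\nu$,
\[ x^2=1, \qquad xzx=\lambda z^{-1}, \qquad \mathsf{h}(xv,xw)=\nu\,\overline{\mathsf{h}(v,w)}. \]
Fix the signs, and let $K$ be the centralizer of $z$ in $GL(n/2,q^2)$. As in Case 1, the maps satisfying the first two conditions form one $K$-orbit, of size $\approx q^D$. The $K$-orbit of $\mathsf{h}$ also has size $\approx q^D$. Counting pairs $(x,\mathsf{h}')$ from these two orbits which satisfy the third condition, we see that it suffices to bound the number of $\mathsf{h}'$ for a fixed $x$.

The form $\mathsf{b}(v,w)=\mathsf{h}'(v,xw)$ determines $\mathsf{h}'$ and satisfies \eqref{forms}. It also satisfies $\overline{\mathsf{b}(xv,xw)}=\nu\mathsf{b}(v,w)$. So it lies in an $\FF_q$-form of the space \eqref{forms}, and there are $\lesssim q^{D/2}$ choices.
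\end{proof}

We also need an elementary fact about signatures. Given a homomorphism from $\Gamma$ to a cyclic group of prime order $t$, let $I$ be the set of $i$ such that $m_i>2$ and $x_i$ has nontrivial image. Put
\[ s_1=\sum_{i \in I}\frac{1}{m_i}, \qquad s_2=\sum_{i \in I}\left(1-\frac{1}{m_i}\right). \]
Let $\mu'=\mu$ if $t=2$, and $\mu'=5\mu/3$ if $t$ is odd.

\begin{lemma} \label{signature}
$s_1 \leq 5\mu'$ and $s_2 \leq 21\mu'$.
\end{lemma}

\begin{proof}
We have $s_2 \leq \mu+2$. Since $t$ divides $m_i$ for $i \in I$, we have $s_1 \leq s_2/3$ if $t=2$, and $s_1 \leq s_2/2$ if $t$ is odd. This proves the lemma if $\mu \geq 1/7$.

If $\mu<1/7$, then $\Gamma$ is a triangle group of type $(2,3,m)$, $(2,4,m)$ with $m \leq 9$, $(2,5,5)$, $(2,5,6)$, $(3,3,4)$ or $(3,3,5)$. A nontrivial homomorphism is nontrivial on at least two of the $x_i$. The possibilities, with upper bounds for the ratios, are as follows.
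\[
\begin{array}{c|l|c|c}
t & \text{type} & s_1/\mu & s_2/\mu \\ \hline
2 & (2,3,m),\ m \geq 8 \text{ even} & 3 & 21 \\
2 & (2,4,m),\ m=5,7,9 & 5 & 15 \\
2 & (2,4,6),\ (2,4,8),\ (2,5,6) & 5 & 19 \\
3 & (2,3,m),\ m \geq 9,\ 3 \mid m & 8 & 28 \\
3 & (3,3,4),\ (3,3,5) & 8 & 16 \\
5 & (2,5,5) & 4 & 16
\end{array}
\]
The lemma holds in each row.
\end{proof}

\begin{prop} \label{twisted}
The subgroups in {\rm (c)} contribute a negligible set.
\end{prop}

\begin{proof}
Fix the cosets of $H$ containing the images of the $x_i$. We may assume that they arise from a homomorphism $\Gamma \to \hat{H}/H$. Let $Y_i$ be the set of solutions of $x^{m_i}=1$ in the $i$th coset. Let $\psi \in \Irr(\hat{H})$, and write $\psi(1)^2=|\hat{H}|^{1-y}$. We seek $\lambda_i$ with
\[ \Big|\sum_{x \in Y_i}\psi(x)\Big| \lesssim |H|^{1-1/m_i+\lambda_i}\,\psi(1)^{1/m_i}. \]
If $i \notin I$, we may take $\lambda_i=0$, by Corollary \ref{sub} or Lemma \ref{invol}. If $i \in I$, H\"older's inequality bounds the sum by each of
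\[ |Y_i|^{1/2}|\hat{H}|^{1/2}, \qquad |Y_i|^{3/4}|\hat{H}|^{1/4}\|\psi\|_4, \qquad |Y_i|\,\psi(1). \]
By Lemma \ref{outer} and the fourth moment bound of Corollary \ref{sub}, we may therefore take for $\lambda_i$ any of
\[ \frac{y}{2m_i}, \qquad \frac{2y-1}{4m_i}+\frac{(1-\sqrt{y})^2}{2}, \qquad \frac{1-y}{2}\left(1-\frac{1}{m_i}\right). \]
So we may take $\sum_i\lambda_i$ to be
\[ \Lambda(y)=\min\left\{\frac{s_1y}{2},\ \frac{s_1(2y-1)}{4}+\frac{(s_1+s_2)(1-\sqrt{y})^2}{2},\ \frac{s_2(1-y)}{2}\right\}. \]

We claim that for $0 \leq y \leq 1$,
\begin{equation} \label{num}
\Lambda(y) \leq \mu'\left(\frac{3-y}{2}-\frac{1}{100}\right).
\end{equation}
We use Lemma \ref{signature} on three intervals.
\begin{itemize}
\item For $y \leq 0.49$, the first term is at most $1.225\mu'$, while $(3-y)/2 \geq 1.255$.
\item For $y \geq 0.9025$, the third term is at most $10.5(1-y)\mu'$, and
\[ (3-y)/2-10.5(1-y)=10y-9 \geq 0.025. \]
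\item In between we use the second term. It is convex in $y$, so it suffices to check the endpoints. At $y=0.49$ it equals $0.04s_1+0.045s_2 \leq 1.145\mu'$, while $(3-y)/2=1.255$. At $y=0.9025$ it equals $0.2025s_1+0.00125s_2 \leq 1.03875\mu'$, while $(3-y)/2=1.04875$.
\end{itemize}
This proves \eqref{num}.

For every prime $t$ we have $\mu'(3-y)/2 \leq \mu(t-1)+\mu(1-y)/2$. So by \eqref{num}, the contribution of $\psi$ in Lemma \ref{frob} is
\[ \lesssim |H|^{1+\mu+\Lambda(y)}\psi(1)^{-\mu} \lesssim |H|^{1+t\mu-\mu/100}. \]
There are $\lesssim 1$ characters and boundedly many choices of cosets. Since $|M| \approx |H| \approx |S|^{1/t}$, we conclude that
\[ [S:M]\,|\Hom(\Gamma,M)| \lesssim |S|^{1+\mu-\mu/(100t)}. \qedhere \]
\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{main}]
We may assume that $\eps<\mu$. Choose $\delta$ as in Lemma \ref{large}, with $\eps/2$ in place of $\eps$. There are $O(n)$ classes of $\delta$-large subgroups, and each such $M$ has at most $[S:M]$ conjugates. So the proportion of homomorphisms with image in a $\delta$-large subgroup is at most $O(n)\,p(S)^{-\mu+\eps/2}$.

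By Propositions \ref{reducible}, \ref{ab} and \ref{twisted}, and the bound for small $M$ at the start of this section, the remaining homomorphisms which are not onto form a negligible set. So their proportion is at most $q^{-cn^2}$ for some $c>0$. Since $q^{n/3} \leq p(S) \leq q^{2n}$, the sum of the two proportions is at most $p(S)^{-\mu+\eps}$ for large $n$.
\end{proof}

{\it Remark:} The fourth moment bound is needed in Proposition \ref{twisted} only when $\mu$ is small. Without it, \eqref{num} fails for the triangle groups of types $(2,3,8)$ and $(2,4,5)$, among others. The Hurwitz group is perfect, so for it the outer cosets play no role.

\end{document}
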